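\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\M{\mathcal M}
\def\G{\mathcal G}
\def\n{\mathcal N}
\def\U{\mathcal U}
\def\s{\mathcal S}
\def\p{\mathcal P}
\def\V{\mathcal V}
\def\rr{\mathcal R}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Id{\mathrm{Id}}
\def\dist{\mathrm{dist}}
\def\diag{\mathrm{diag}}
\def\e{\epsilon}
\def\a{\alpha}
\def\b{\beta}
\def\la{\lambda}
\def\va{\varphi}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Measurable rigidity of irreducible cocycles]
{Measurable rigidity of irreducible cocycles\\ over hyperbolic systems}
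\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two smooth $GL(d,\R)$-valued cocycles over a transitive Anosov diffeomorphism are smoothly cohomologous if they are measurably cohomologous and one of them is irreducible. Irreducibility holds on an open dense set of cocycles in every dimension. We assume no fiber bunching, no condition on the Lyapunov exponents, and no integrability of the conjugacy. In fact, an irreducible cocycle is determined by the measurable class of its restriction to the top Oseledets space. We also obtain a version for bunched H\"older cocycles, which covers random products of matrices. An example shows that, without irreducibility, measurable cohomology need not even preserve the periodic eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares the measurable and the smooth classification of linear cocycles over a transitive Anosov diffeomorphism $f:\M\to\M$. A function $A:\M\to GL(d,\R)$ generates the cocycle
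$$
A^0_x=\Id,\qquad A^n_x=A(f^{n-1}x)\cdots A(x),\qquad A^{-n}_x=(A^n_{f^{-n}x})^{-1},
$$
which we also call $A$.

\begin{definition}
An {\em intertwiner} from a cocycle $B$ to a cocycle $A$ is a family of linear maps $C(x)$ such that
\begin{equation}\label{conj}
A(x)\,C(x)=C(fx)\,B(x).
\end{equation}
An invertible intertwiner is a {\em conjugacy}. If a measurable (H\"older, smooth) conjugacy exists, the cocycles are measurably (H\"older, smoothly) {\em cohomologous}.
\end{definition}

Liv\v{s}ic \cite{Liv} showed that a measurable conjugacy between scalar H\"older cocycles is H\"older. His theorem suggests two questions about matrix cocycles.

\vskip.1cm
\noindent{\bf Question 1.} {\it Must a measurable conjugacy between H\"older or smooth cocycles be continuous?}

\vskip.1cm
\noindent{\bf Question 2.} {\it Must measurably cohomologous cocycles be continuously or smoothly cohomologous, possibly by a different conjugacy?}
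\vskip.1cm

The first is Question 1 of Sadovskaya \cite{S13}, and the second is Question (2) of Butler \cite{Bu}. Both have positive answers for compact groups \cite{PP,P} and under bounded distortion \cite{Sch}. The paper \cite{S13} treats pairs of $GL(2,\R)$-valued cocycles that have one Lyapunov exponent or two transverse H\"older invariant sub-bundles. In higher dimension, a measurable conjugacy is H\"older if one cocycle is uniformly quasiconformal \cite{S15,Bu}, or if one has one exponent and the other is fiber bunched \cite{KSW}; see also \cite{D}. The same is true if one cocycle is constant and the other is close to it \cite{KSW} or has conjugate periodic data \cite{KS26}.

In essence, all these results concern cocycles that have one exponent or split continuously into blocks with one exponent. Beyond this class the picture has been negative. Pollicott and Walkden \cite{PW} found smooth triangular cocycles, arbitrarily close to the identity, that are measurably but not continuously cohomologous. In view of such examples, Butler \cite{Bu} asked whether any general theorem on Question 2 is possible.

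We prove such a theorem. {\it If $A$ belongs to an open dense set of smooth cocycles, then every smooth cocycle measurably cohomologous to $A$ is smoothly cohomologous to $A$.} The actual hypothesis on $A$ is irreducibility. The exponents are arbitrary, and the Oseledets splitting may be discontinuous. For irreducible cocycles we also answer Question 1: a measurable conjugacy always agrees with a smooth one on the top Oseledets space, but in general not on the other spaces.

The proof has three steps. First, the measurable conjugacy gives sections along one unstable and one stable leaf whose matrix coefficients are the same for $A$ and $B$. This step uses Ledrappier's invariance principle \cite{Le,AV}. Next, we iterate these sections past a periodic point and expand them to all orders, in distributions supported on its invariant manifolds. These distributions replace the holonomies, which do not exist without bunching. Irreducibility, duality and a dimension count then give smooth intertwiners along the two manifolds that agree at the homoclinic points. Finally, we extend them to $\M$.

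Working at homoclinic points goes back to Parry \cite{P}, and Ceki\'c and Lefeuvre \cite{CL} brought representation theory into this method in the unitary case. Our expansions are a local and elementary form of the resonance expansions for transfer operators \cite{GL}. Gogolev and Rodriguez Hertz \cite{GRH} introduced a related principle for expanding maps, by which generic data force a smooth conjugacy. Our generic condition is modeled on the pinching and twisting of Bonatti and Viana \cite{BV}.

\section{Statement of results}

\subsection*{Assumptions}
{\em Throughout, $f$ is a transitive $C^\infty$ Anosov diffeomorphism of a compact connected manifold $\M$, and smooth means $C^\infty$. We fix a Riemannian metric and $\theta<1$ such that $\|Df|E^s\|<\theta$ and $\|Df^{-1}|E^u\|<\theta$.

We also fix an ergodic invariant probability measure $\mu$ with full support and local product structure. The latter means that $\mu$ is locally equivalent to a product of measures on stable and unstable plaques, as is the case for equilibrium states of H\"older potentials. Measurable objects are defined $\mu$-almost everywhere. We write $E_A(x)$ for the Oseledets space of the largest Lyapunov exponent of $A$.}
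\vskip.2cm

A group of matrices is irreducible if and only if, for any nonzero vector $v$ and nonzero covector $w$, some coefficient $wgv$ is nonzero. We use the same idea for cocycles. A {\em $u$-section} is a smooth function $\sigma:D\to\R^d$ on an open disc in an unstable leaf. An {\em $s$-section} is a smooth function $\tau:D'\to(\R^d)^*$ on an open disc in a stable leaf. Their {\em matrix coefficients} are the numbers
$$
\tau(f^nz)\,A^n_z\,\sigma(z),\qquad n\in\Z,\quad z\in D\cap f^{-n}D'.
$$

\begin{definition}\label{irr}
A smooth cocycle is {\em irreducible} if any $u$-section $\sigma\not\equiv0$ and any $s$-section $\tau\not\equiv0$ have a nonzero matrix coefficient.
\end{definition}

Here is the main result.

\begin{theorem}\label{main}
Let $A,B:\M\to GL(d,\R)$ be smooth, with $A$ irreducible. If $A$ and $B$ are measurably cohomologous, then they are smoothly cohomologous. More precisely, for every measurable conjugacy $C$ from $B$ to $A$ there is a unique smooth conjugacy that agrees with $C$ on $E_B(x)$ for almost every $x$.
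\end{theorem}

In particular, $A$ and $B$ have conjugate periodic data and the same exponents for every invariant measure. The theorem also shows that H\"older cohomology implies smooth cohomology. Regularity theorems such as \cite{NT} do not give this, since the H\"older conjugacy itself may fail to be smooth.

The next theorem shows that the hypothesis is generic, and that for bunched cocycles it follows from the usual notion of irreducibility. A $\b$-H\"older cocycle is {\em fiber bunched} if $\|A^n_x\|\,\|(A^n_x)^{-1}\|\,\theta^{\b n}$ tends to zero exponentially, uniformly in $x$. By a sub-bundle we always mean a nonzero proper one.

\begin{theorem}\label{generic}
\begin{itemize}
\item[(i)] For every $d$, the irreducible cocycles contain an open dense subset of $C^\infty(\M,GL(d,\R))$.
\item[(ii)] A smooth cocycle that is fiber bunched with $\b=1$ and has no continuous invariant sub-bundle is irreducible.
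\end{itemize}
\end{theorem}

The open set in (i) is described explicitly in Section \ref{sec generic}, in terms of one periodic point and one homoclinic point. An irreducible cocycle has no smooth invariant sub-bundle over a nonempty open invariant set: otherwise we could take $\sigma$ in the sub-bundle and $\tau$ in its annihilator. We do not know whether this property is equivalent to irreducibility.

Theorem \ref{main} is a special case of the following statement, which involves only the top Oseledets spaces.

\begin{theorem}\label{top}
Let $A$ be a smooth irreducible cocycle of dimension $d$, and let $B$ be a smooth cocycle of dimension $d'\le d$. Suppose that $C(x):E_B(x)\to E_A(x)$ is a nonzero measurable intertwiner. Then $d'=d$, and $C$ is almost everywhere the restriction of a unique smooth conjugacy from $B$ to $A$.
\end{theorem}

\begin{corollary}\label{Q1}
Let $A$ be smooth and irreducible. Then all measurable conjugacies between $A$ and smooth cocycles are smooth if and only if $A$ has only one Lyapunov exponent for $\mu$.
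\end{corollary}

\begin{corollary}\label{sums}
Two direct sums of smooth irreducible cocycles are measurably cohomologous if and only if they are smoothly cohomologous.
\end{corollary}

For H\"older cocycles we need a bunching assumption. In the next theorem $f$ may also be a mixing subshift of finite type, with its usual metric of base $\theta$. Holonomies are recalled in Section \ref{sec hol}.

\begin{theorem}\label{holder}
Let $A,B:\M\to GL(d,\R)$ be $\b$-H\"older. Suppose that
\begin{equation}\label{2bunch}
\big(\|A^n_x\|\,\|(A^n_x)^{-1}\|\big)^2\,\theta^{\b n}\to0\quad\text{exponentially, uniformly in }x,
\end{equation}
and that the same holds for $B$. Suppose also that no $\b$-H\"older sub-bundle is invariant under both $A$ and its holonomies. If $A$ and $B$ are measurably cohomologous, then there is a $\b$-H\"older conjugacy between them that intertwines their holonomies.
\end{theorem}

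\begin{corollary}\label{random}
Let $A_1,\dots,A_k$ and $B_1,\dots,B_k$ be matrices in $GL(d,\R)$, and suppose that the $A_i$ have no common nontrivial invariant subspace. If the cocycles $A_{x_0}$ and $B_{x_0}$ over a fully supported Bernoulli shift are measurably cohomologous, then $A_i=CB_iC^{-1}$ for some matrix $C$ and all $i$.
\end{corollary}

By \cite{PW}, irreducibility cannot be omitted from Theorem \ref{main}. The following example shows that it cannot be replaced by the absence of continuous invariant sub-bundles. It also shows that measurable cohomology alone does not force the periodic eigenvalues to agree, so Theorem \ref{main} is not a formal consequence of a statement about periodic data.

\begin{example}\label{ex}
Let $f$ be an automorphism of $\,\T^2$ with eigenvalues $\kappa>1$ and $\kappa^{-1}$. There is a smooth cocycle $A:\T^2\to SL(2,\R)$ such that
\begin{itemize}
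\item[(i)] $A$ has no continuous invariant sub-bundle;
\item[(ii)] $A$ is measurably cohomologous to the constant cocycle $\diag(\kappa^{-1},\kappa)$;
\item[(iii)] $A^n_p$ has eigenvalues $\kappa^{\pm n}$ whenever $f^np=p\ne0$, but $A(0)$ has eigenvalues $\kappa^{\pm3}$.
\end{itemize}
\end{example}

\section{Preliminaries}

\subsection{Stable and unstable leaves}
The leaves $W^s(x)$ and $W^u(x)$ are uniformly smooth and dense in $\M$. Each derivative of $f^{-n}$ along unstable leaves is $O(\theta^n)$. Since $f$ is mixing, if $D$ is a nonempty open subset of an unstable leaf, then $\bigcup_{n\ge0}f^nD$ meets each stable leaf in a set that is dense in the leaf topology. The symmetric statements also hold. For nearby points we write $[x,y]=W^u_{loc}(x)\cap W^s_{loc}(y)$. The {\em homoclinic points} of a periodic point $p$ are the points of $W^u(p)\cap W^s(p)$.

\begin{lemma}\label{leaves}
If $\mu(X)=1$, then $W^u(x)\cap W^s(y)\subset X$ for $\mu\times\mu$-almost every $(x,y)$.
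\end{lemma}

\begin{proof}
By the local product structure, the preimage of a null set under the bracket is null. So the same is true for each of the partially defined maps
$$
Z_n(x,y,w,w')=\big[\,f^n[f^{-n}x,f^{-n}w],\;f^{-n}[f^nw',f^ny]\,\big].
$$
Thus for almost every $(x,y)$ and every $n$, we have $Z_n\in X$ for almost every $(w,w')$ in the domain. Let $z\in W^u(x)\cap W^s(y)$ and let $n$ be large. For all $w,w'$ sufficiently close to $z$ we have $Z_n=[[z,w],[w',z]]=z$. Since $\mu$ has full support, $z\in X$.
\end{proof}

\subsection{Holonomies}\label{sec hol}
A $\b$-H\"older fiber bunched cocycle $F$ has holonomies
$$
H^u_{x,y}=\lim_{n\to\infty}F^n_{f^{-n}y}F^{-n}_x\quad(y\in W^u(x)),\qquad
H^s_{x,y}=\lim_{n\to\infty}(F^n_y)^{-1}F^n_x\quad(y\in W^s(x)).
$$
They commute with $F$, and they satisfy $H_{y,z}H_{x,y}=H_{x,z}$. On local leaves they are continuous in $(x,y)$, with $\|H_{x,y}-\Id\|\le K\dist(x,y)^\b$; see \cite{KS13}. A direct sum of fiber bunched cocycles has holonomies with the same properties. The following fact is standard.

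\begin{lemma}\label{parry}
Let $p$ be periodic, and let $Y$ be a subspace such that $H^u_{p,z}Y=H^s_{p,z}Y$ for all homoclinic points $z$. Then $Y$ is the value at $p$ of a $\b$-H\"older family of subspaces that is invariant under holonomies.
\end{lemma}

\begin{proof}
Put $Y(z)=H^u_{p,z}Y$ for homoclinic $z$. The bracket of two nearby homoclinic points is homoclinic. So $Y(z)$ is $\b$-H\"older on this dense set, and it extends by continuity.
\end{proof}

\subsection{The invariance principle}
We use the following form of Ledrappier's theorem \cite{Le}; see also \cite{AV}. It is obtained by applying that theorem to Dirac measures on the projectivization of an exterior power.

\begin{theorem}\label{led}
Let $g$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\rr$ be a measurable partition whose iterates generate, and such that $g$ maps each atom into an atom. Let $G$ be a linear cocycle over $g$ that is constant on atoms, with $\log\|G^{\pm1}\|$ integrable and only one Lyapunov exponent. Then each measurable $G$-invariant family of subspaces is essentially constant on almost every atom.
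\end{theorem}

\subsection{Extension from the homoclinic points}

\begin{lemma}\label{extend}
Let $G$ be a smooth linear cocycle, and let $p$ be a fixed point of $f$. Let $c^u$ and $c^s$ be smooth solutions of $c(fx)=G(x)c(x)$ along $W^u(p)$ and $W^s(p)$ respectively. If they agree at all homoclinic points, then they are restrictions of one smooth function on $\M$.
\end{lemma}

\begin{proof}
Take any $r\ge1$ with $\theta^r\sup\|G\|<1$. Let $a_j(R)$ be the supremum of the $j$-th leafwise derivative of $c^u$ on the ball of radius $R$ about $p$ in $W^u(p)$. Put $b(R)=\sum_{j\le r}a_j(R)$, which is finite. We differentiate the identity $c^u(x)=G^N_{f^{-N}x}c^u(f^{-N}x)$ for a fixed large $N$ and obtain
$$
b(R)\le\tfrac14\,a_r(R/2)+K\sum_{j<r}a_j(R/2),
$$
with $K$ independent of $R$. Interpolation on unit balls gives, for any $\e>0$,
$$
\sum_{j<r}a_j(R/2)\le\e\,a_r(R/2+1)+K_\e\,a_0(R/2+1).
$$
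For any $\e'\in(0,1)$, some compact disc in $W^s(p)$ meets every unstable ball of radius $\e'$. Let $S$ be the maximum of $|c^s|$ on this disc. Since $c^u=c^s$ at homoclinic points,
$$
a_0(R/2+1)\le S+\e'a_1(R/2+2).
$$
Choosing $\e$ and then $\e'$ small, we get $b(R)\le\frac12b(R)+K'$ for all $R\ge4$. Hence each leafwise derivative of $c^u$ is bounded on all of $W^u(p)$. The same argument applies to $c^s$.

The bracket of nearby homoclinic points is homoclinic. So the common restriction of $c^u$ and $c^s$ to the homoclinic points is Lipschitz, and it extends to a continuous function $c$ on $\M$. This function equals $c^u$ and $c^s$ on the two leaves. Every local unstable leaf is a $C^\infty$ limit of plaques of $W^u(p)$. By the Arzel\`a--Ascoli theorem, $c$ is uniformly smooth along unstable leaves, and likewise along stable leaves. By Journ\'e's lemma \cite{J}, $c$ is smooth.
\end{proof}

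\section{From a measurable conjugacy to matrix coefficients}\label{sec meas}

The results of this section hold for H\"older cocycles, and also over mixing subshifts of finite type. Part (i) of the next proposition is in the spirit of Ruelle's perturbation theorem \cite{R}, and we prove it by the Lyapunov norm estimate of \cite{K}.

\begin{proposition}\label{parallel}
Let $F$ be a $\b$-H\"older cocycle, and let $\Gamma(x)\subset E_F(x)$ be a measurable invariant family of subspaces. There is an invariant set $X$ of full measure such that the following hold for $x\in X$ and $v\in E_F(x)$.
\begin{itemize}
\item[(i)] The limit $\sigma_{x,v}(y)=\lim_{n\to\infty}F^n_{f^{-n}y}F^{-n}_xv$ exists for all $y\in W^u(x)$. It is smooth in $y$ if $F$ is smooth.
\item[(ii)] If $v\in\Gamma(x)$ and $y\in X\cap W^u(x)$, then $\sigma_{x,v}(y)\in\Gamma(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\chi$ be the top exponent and let $\e>0$ be small. The Lyapunov norms $|v|_x=\sum_{n\ge0}e^{-(\chi+\e)n}|F^n_xv|$ satisfy, for almost every $x$,
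$$
|F(x)v|_{fx}\le e^{\chi+\e}|v|_x\qquad\text{and}\qquad|v|\le|v|_{f^{-i}x}\le Ke^{\e i}|v|\quad(i\ge0).
$$
Fix a compact part of $W^u(x)$. In this proof $K$ may depend on it and on $x$, $v$ and $\e$. For $y$ in this part, the norm of $F(f^{-i}y)$ from $|\cdot|_{f^{-i}x}$ to $|\cdot|_{f^{-i+1}x}$ is at most $e^{\chi+\e}+Ke^{\e i}\theta^{\b i}$. The error terms are summable, so
\begin{equation}\label{growth}
\|F^j_{f^{-i}y}\|\le Ke^{\e i}e^{(\chi+\e)j}\quad\text{for }0\le j\le i.
\end{equation}
Also $|F^{-n}_xv|\le Ke^{-(\chi-\e)n}$. Consecutive terms of the sequence in (i) differ by
$$
T_n(y)=F^n_{f^{-n}y}\big(F(f^{-n-1}y)-F(f^{-n-1}x)\big)F^{-n-1}_xv.
$$
Hence $|T_n|\le Ke^{3\e n}\theta^{\b n}$, and the limit exists.

If $F$ is smooth, the middle factor of $T_n$ is $O(\theta^n)$ in every $C^r$ norm. An $r$-th derivative of $F^n_{f^{-n}y}$ is a sum of $O(n^r)$ products. Each consists of at most $r$ bounded differentiated factors and at most $r+1$ blocks to which \eqref{growth} applies. So $\|T_n\|_{C^r}=O(n^re^{(r+3)\e n}\theta^n)$. Since $\e$ is arbitrary, the limit is smooth.

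(ii) Applying \eqref{growth} to $\sum_{n\ge m}F^{-m}_yT_n(y)$, we find $\e_0>0$ such that
\begin{equation}\label{asymp}
|F^{-m}_y\sigma_{x,v}(y)-F^{-m}_xv|=O(e^{-(\chi+\e_0)m}).
\end{equation}
Call a point regular if it is Oseledets regular and the above estimates hold there. At a regular point $y$, no nonzero vector decays under $F^{-m}_y$ at a rate faster than $\chi$, and the rate $\chi$ characterizes $E_F(y)$. So \eqref{asymp} determines $\sigma_{x,v}(y)$, and this vector lies in $E_F(y)$. Therefore the maps $H_{x,y}v=\sigma_{x,v}(y)$ are isomorphisms $E_F(x)\to E_F(y)$ for regular $x,y$ in one leaf. They commute with $F$ and satisfy $H_{y,z}H_{x,y}=H_{x,z}$.

Let $\rr$ be the partition into unstable plaques of a Markov partition. Its boundaries are null, since $\mu$ is ergodic and fully supported, and $f^{-1}\rr(x)\subset\rr(f^{-1}x)$. Let $\V(x)$ be the space of $H$-invariant sections of $E_F$ over the regular points of $\rr(x)$. It depends only on the atom, and evaluation at $x$ identifies it with $E_F(x)$. We give $\V(x)$ the essential supremum norm for the conditional measure on $\rr(x)$. Using John's ellipsoid, we identify it with $\R^k$, measurably in the atom and with uniformly bounded distortion.

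In these coordinates $F^{-1}$ induces a cocycle $G(x):\V(x)\to\V(f^{-1}x)$ over $f^{-1}$. It is constant on atoms and measurably cohomologous to $F^{-1}|E_F$. The map $G(x)^{-1}$ restricts a section to $f^{-1}\rr(x)$ and applies $F$, so $\|G^{-1}\|$ is bounded. Thus $\log|\det G|$ is bounded below, and it differs from a bounded function by a measurable coboundary. By the ergodic theorem and recurrence, it is integrable. Since $\|G\|\le|\det G|\,\|G^{-1}\|^{k-1}$, the function $\log\|G\|$ is integrable too.

Measurably cohomologous integrable cocycles have the same exponents, so $G$ has only one. By Theorem \ref{led}, $H_{x,y}\Gamma(x)=\Gamma(y)$ for all $x,y$ that lie in one atom and in a set $X$ of full measure. We may assume that $X$ is invariant and that its points have dense backward orbits. If $x\in X$ and $y\in W^u(x)$, then $f^{-n}x$ and $f^{-n}y$ lie in one atom for some $n$. This proves (ii).
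\end{proof}

Let $E^*_A(y)$ be the annihilator of the lower Oseledets spaces of $A$. It is the top Oseledets space of the cocycle $w\mapsto wA(f^{-1}y)$ over $f^{-1}$, whose top exponent equals that of $A$. Applied to this cocycle, Proposition \ref{parallel} gives $s$-sections. We extend an intertwiner $C:E_B\to E_A$ by zero on the lower Oseledets spaces of $B$.

\begin{proposition}\label{match}
Let $C:E_B\to E_A$ be a nonzero measurable intertwiner between H\"older cocycles. For almost every $(x,y)$ and all $v\in E_B(x)$ and $w\in E_A^*(y)$, the sections along $W^u(x)$ and $W^s(y)$ given by Proposition \ref{parallel}(i), with
$$
\sigma_A(x)=C(x)v,\quad\sigma_B(x)=v,\quad\tau_A(y)=w,\quad\tau_B(y)=wC(y),
$$
have the same matrix coefficients:
\begin{equation}\label{equal}
\tau_A(f^nz)A^n_z\sigma_A(z)=\tau_B(f^nz)B^n_z\sigma_B(z)
\end{equation}
for all $n\in\Z$ and all $z$ at which both sides are defined.
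\end{proposition}

\begin{proof}
Let $n\to+\infty$ and $n\to-\infty$ in $A^n_xC(x)=C(f^nx)B^n_x$, along returns to a set where $C$ is bounded. This shows that $A$ and $B$ have the same top exponent. So $F=A\oplus B$ has $E_F=E_A\oplus E_B$. We apply Proposition \ref{parallel} to the graph $\{(Cv,v)\}\subset E_F$, and its dual version to $\{(w,wC)\}\subset E_F^*$. We obtain an invariant set $X$ of full measure on which $\sigma_A=C\sigma_B$ and $\tau_B=\tau_AC$, provided that $x,y\in X$. By Lemma \ref{leaves}, for almost every $(x,y)$ all the sets $W^u(x)\cap f^{-n}W^s(y)$ lie in $X$. Now \eqref{equal} follows from \eqref{conj}.
\end{proof}

\section{Currents at a periodic point}\label{sec currents}

In this section $F$ is a smooth cocycle, and we let it act on the complexified fiber $V$.

\subsection{Currents and orthogonality}
A {\em current} along a smooth disc $W$ is a $V$-valued generalized function that has the form
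\begin{equation}\label{current}
\xi=\sum_{|b|\le j}\xi_b(u)\,\partial_s^b\delta(s),\qquad\xi_b\text{ smooth},
\end{equation}
in local coordinates $(u,s)$ in which $W=\{s=0\}$. The least such $j$ is its {\em order}. These notions do not depend on the coordinates. A current of order zero is a section along $W$ times a nowhere vanishing scalar current, and we often identify it with the section. For $|b|=j$ we have
\begin{equation}\label{reduce}
s^b\xi=\pm\,b!\;\xi_b(u)\,\delta(s).
\end{equation}
So every nonzero current locally has a nonzero multiple of order zero.

A {\em dual current} is a $V^*$-valued generalized density of the same form. A {\em $u$-current} is a current along an open subset of an unstable leaf, and an {\em $s$-current} is a dual current along an open subset of a stable leaf. Both are understood in the leaf topology.

Suppose that a current $\xi$ and a dual current $\eta$ lie on discs of complementary dimensions that meet transversally at $z$. Their product is a well-defined distribution supported at $z$ \cite[Theorem 8.2.10]{H}. We denote its integral by $\<\xi,\eta\>_z$. In coordinates in which $\xi$ is as in \eqref{current} and $\eta=\sum_a\eta_a(s)\partial_u^a\delta(u)$,
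$$
\<\xi,\eta\>_z=\sum_{a,b}(-1)^{|a|+|b|}\,\partial^b\eta_a(0)\,\partial^a\xi_b(0).
$$
This number depends smoothly on finitely many derivatives of the discs and of the coefficients.

A $u$-current and an $s$-current are {\em orthogonal} if $\<\va\xi,\eta\>_z=0$ at every common point $z$ and for every smooth function $\va$. For sections this means that $\tau(z)\sigma(z)=0$ at every common point. The cocycle acts by
$$
L\xi=(F\xi)\circ f^{-1},\qquad L'\eta=|\det Df|\,(\eta\circ f)\,F,
$$
and $\<L\xi,\eta\>_{fz}=\<\xi,L'\eta\>_z$. The operator $L'$ has the same form as $L$, with $f^{-1}$ in place of $f$.

Given a real $u$-section $\sigma$, we define
\begin{equation}\label{N}
\G=\{L^n\sigma:n\in\Z\},\qquad\n^s=\G^\perp,\qquad\n^u=(\n^s)^\perp.
\end{equation}
Here $\perp$ denotes the set of all currents of the other type that are orthogonal to a given family. The families $\n^u\supset\G$ and $\n^s$ are invariant under $L^{\pm1}$ and $(L')^{\pm1}$ respectively. They are closed under restriction, addition, complex conjugation, and multiplication by smooth functions.

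\subsection{Eigencurrents}
We fix a periodic point $p$ of period $q$. For the rest of this section we replace $f$ and $F$ by their $q$-th iterates, keeping the families \eqref{N} unchanged.

Choose coordinates near $p$ with $W^u_{loc}(p)=\{s=0\}$ and $W^s_{loc}(p)=\{u=0\}$. Let $D$ be a small closed ball about $p$ in $W^u_{loc}(p)$. Write $Df_p=\Lambda_u\oplus\Lambda_s$ and $J=|\det\Lambda_s|$. Let $\p$ be the span of the currents $u^a\partial_s^b\delta(s)$, bigraded by $|a|$ and $|b|$. If we replace $f$ by $Df_p$ and $F$ by $F(p)$, then $L$ becomes the operator
$$
L_0=JF(p)\otimes L_*\quad\text{on }V\otimes\p.
$$
The eigenvalues of $L_*$ are the monomials in the eigenvalues of $\Lambda_u^{-1}$ and $\Lambda_s$. Let $Q(\rho)$ be the number of these monomials with modulus at least $\rho$, counted with multiplicity. It grows polynomially in $\log(1/\rho)$.

Suppose that the top order coefficients of a current along $D$ are not all flat at $p$. Its {\em leading term} is obtained by keeping only these coefficients, and only their Taylor terms of the lowest degree that occurs. It is a bihomogeneous element of $V\otimes\p$. Order and Taylor degree define an $L$-invariant filtration, and $L$ acts on its graded pieces by $L_0$.

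For $\la\ne0$, let $\U_\la$ be the space of currents along $D$ annihilated by a power of $L-\la$. They extend uniquely to solutions of the same equation along $W^u(p)$. We define $\s_\la$ in the same way, using $L'$ and $W^s(p)$. Below, $K$ denotes a large constant that depends only on $f$, $F$ and the chart.

\begin{lemma}\label{spectral}
\begin{itemize}
\item[(i)] The dimension of $\,\U_\la$ is the multiplicity of $\la$ as an eigenvalue of $L_0$. Every nonzero element of $\bigoplus_\la\U_\la$ has a leading term.
\item[(ii)] The order zero elements of $\bigoplus_\a\U_{J\a}$, where $\a$ runs over the eigenvalues of $F(p)$, take all values in $V$ at $p$.
\item[(iii)] The pairing $\<\cdot,\cdot\>_p$ between $\U_\la$ and $\s_{\la'}$ is perfect if $\la=\la'$ and zero otherwise.
\end{itemize}
The analogues of (i) and (ii) hold for $\s_\la$.
\end{lemma}

\begin{proof}
The order $j$ coefficients of $L\xi$ are obtained from those of $\xi$ by composing with the contraction $f^{-1}|D$ and multiplying by a smooth matrix of norm at most $K\theta^j$. To these are added terms in which coefficients of order $i>j$ are differentiated at most $i-j$ times. Hence $L$ is bounded and block triangular on the Banach space
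$$
X_{N,r}=\Big\{\textstyle\sum_{|b|<N}\xi_b\,\partial_s^b\delta(s)\;:\;\xi_b\in C^{r+|b|}(D)\Big\}.
$$
Let $X^0$ be the subspace where the derivatives of each $\xi_b$ of order less than $r+|b|$ vanish at $p$. It is invariant and has finite codimension. If $h\in C^m$ vanishes at $p$ together with its derivatives of order less than $m$, then $\|h\circ f^{-n}\|_{C^m}=O(\theta^{mn}\|h\|_{C^m})$. By the Leibniz rule, each diagonal block of $L|X^0$ has spectral radius at most $K\theta^r$, and hence so does $L|X^0$.

It follows that the spectrum of $L$ in $\{|\la|>K\theta^r\}$ consists of the eigenvalues of $L$ on $X_{N,r}/X^0$, with the same multiplicities. On this quotient $L$ is block triangular, with diagonal blocks given by $L_0$. So for $|\la|>K\theta^{\min(N,r)}$ the multiplicity is that of $L_0$. The corresponding generalized eigenspace is then independent of $N$ and $r$, so it consists of smooth currents and equals $\U_\la$.

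The top order coefficients of a nonzero element of $\bigoplus\U_\la$ form a sum of generalized eigenvectors of a diagonal block, with nonzero eigenvalues. They cannot be flat, since the bound $K\theta^r$ would then apply for every $r$. This proves (i).

Evaluation at $p$ maps $X_{1,r}$ onto $V$ and intertwines $L$ with $JF(p)$. This gives (ii).

The second claim of (iii) holds because $L$ and $L'$ are adjoint. Let $0\ne\xi\in\U_\la$. Since $\xi$ is not flat, $\<\xi,\eta\>_p\ne0$ for some dual current $\eta$ along $W^s_{loc}(p)$. Take $\rho<|\la|$. By the spectral decomposition for $L'$, we can write $\eta$ as a finite sum of elements of the spaces $\s_{\la'}$ plus a remainder $\eta_-$ such that $\<L^n\xi,\eta_-\>_p=O(\rho^n)$. This sequence is a polynomial in $n$ times $\la^n$, so it vanishes. Thus $\xi$ pairs nontrivially with $\s_\la$. By symmetry, the pairing is perfect.
\end{proof}

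\subsection{Expansion and duality}
We put $\n^u_\la=\n^u\cap\U_\la$ and $\n^s_\la=\n^s\cap\s_\la$.

\begin{lemma}\label{expansion}
Let $\xi\in\n^u$ have order zero, and let $z\in W^s(p)$ be a point of its domain. For each $\la\ne0$ there is $\xi_\la\in\n^u_\la$ such that $\<\xi_\la,\eta\>_p=\<\xi,\eta\>_z$ for all $\eta\in\s_\la$.
\end{lemma}

\begin{proof}
We may replace $\xi$ and $z$ by iterates. So we assume that for every $n\ge0$ the domain of $L^n\xi$ contains a plaque through $f^nz$ that is the graph of a function $g_n$ over a neighborhood of $D$. On this plaque
$$
L^n\xi=\sigma_n(u)\,\delta(s-g_n(u)).
$$
The functions $g_n$ are bounded in every $C^r$ norm, and $\|g_n\|_{C^0}=O(\theta^n)$. By interpolation, $\|g_n\|_{C^r}=O(\theta^{n/2})$ for every $r$. The coefficient $\sigma_n$ is a product of $n+O(1)$ uniformly smooth factors, each composed with an iterate of $f^{-1}$ along unstable leaves. Hence $\|\sigma_n\|_{C^r}=O(K^n)$ for every $r$, with $K$ independent of $r$.

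Choose $\rho\in(0,|\la|)$ that is not the modulus of an eigenvalue of $L_0$. Choose $N$ with $\rho_0=K\theta^{N/2}<\rho$, and set
$$
\zeta_n=\sum_{|b|<N}\frac{\sigma_n(u)\,(-g_n(u))^b}{b!}\;\partial_s^b\delta(s).
$$
Let $\eta$ be a dual current along a disc that crosses $D$ transversally. We apply Taylor's formula to the function $t\mapsto\<\sigma_n\,\delta(s-tg_n),\eta\>$ on $[0,1]$. Its Taylor polynomial of degree $N-1$ takes the value $\<\zeta_n,\eta\>$ at $t=1$. Its $N$-th derivative is the pairing of $\eta$ with a current whose coefficients are multiples of $\sigma_ng_n^b$ with $|b|=N$. Therefore
\begin{equation}\label{taylor}
\<L^n\xi,\eta\>=\<\zeta_n,\eta\>+O(\rho_0^n).
\end{equation}
The pairings are taken at the intersection points with the graph of $g_n$ and with $D$ respectively. The estimate is uniform over compact smooth families of such $\eta$.

The dual currents $s^b\partial_u^a\delta(u-u_0)\,w$, with $u_0\in D$ and $w\in V^*$, read off the derivatives of the coefficients of a current along $D$. We apply \eqref{taylor} to them at time $n+1$, and to their images under $L'$ at time $n$. This gives
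$$
\|\zeta_{n+1}-L\zeta_n\|_{X_{N,r}}=O(\rho_0^n)\quad\text{for every }r.
$$
Let $r\ge N$, and let $\Pi$ be the spectral projection of $X_{N,r}$ onto $\bigoplus_{|\la'|>\rho}\U_{\la'}$. On the kernel of $\Pi$ the spectral radius is less than $\rho$. Summing the errors forward on the kernel and backward on the range, we obtain
$$
\zeta_n=L^n\zeta+O(\rho^n)\ \text{ in }X_{N,r},\qquad\text{where }\ \zeta=\lim_{n\to\infty}L^{-n}\Pi\zeta_n=\sum_{|\la'|>\rho}\xi_{\la'}
$$
and $\xi_{\la'}\in\U_{\la'}$. The limit does not depend on $r$. Together with \eqref{taylor}, this shows that for each $\eta$ as above
\begin{equation}\label{expand}
\<L^n\xi,\eta\>=\sum_{|\la'|>\rho}\<L^n\xi_{\la'},\eta\>+O(\rho^n).
\end{equation}
Each term of the sum is a polynomial in $n$ times $(\la')^n$. A sum of such terms is $O(\rho^n)$ only if every one of them vanishes for all $n\in\Z$.

If $\eta\in\s_\la$, the left side of \eqref{expand} equals $\<\xi,(L')^n\eta\>_z$, which is a polynomial times $\la^n$. Comparing the two sides at $n=0$ gives $\<\xi,\eta\>_z=\<\xi_\la,\eta\>_p$.

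If $\eta\in\n^s$ crosses the interior of $D$, the left side of \eqref{expand} is zero. So $\<L^n\xi_\la,\eta\>=0$ for all $n\in\Z$. Any point of $W^u(p)$ is brought into the interior of $D$ by a backward iterate. Since $\n^s$ is invariant and closed under multiplication by functions, we conclude that $\xi_\la\in\n^u$.
\end{proof}

\begin{proposition}\label{duality}
The spaces $\n^u_\la$ and $\n^s_\la$ are the annihilators of each other for the pairing $\<\cdot,\cdot\>_p$.
\end{proposition}

\begin{proof}
They are orthogonal by definition. Suppose that $\eta\in\s_\la$ annihilates $\n^u_\la$. Let $\xi\in\G$, let $\va$ be smooth, and let $z\in W^s(p)$ be in the domain of $\xi$. By Lemma \ref{expansion},
$$
\<\va\xi,\eta\>_z=\<(\va\xi)_\la,\eta\>_p=0.
$$
Thus $\eta\in\G^\perp=\n^s$. The claim now follows from Lemma \ref{spectral}(iii).
\end{proof}

\subsection{A dimension count}
Let $m=\dim V$, and let $\U_{\ge\rho}=\bigoplus_{|\la|\ge\rho}\U_\la$. By Lemma \ref{spectral}(i), if $K$ is large then
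\begin{equation}\label{count}
m\,Q(K\rho)\le\dim\U_{\ge\rho}\le m\,Q(\rho/K).
\end{equation}

\begin{lemma}\label{rank}
Let $\n$ be a linear space of currents along $D$ that is closed under multiplication by smooth functions. Suppose that there is no point at which the values of its order zero elements span $V$. Then
$$
\dim(\n\cap\U_{\ge\rho})\le(m-1)\,Q(\rho/K).
$$
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_m$ be a basis of $V$. Suppose that for each $i$ there were an order zero element of $\n$ with leading term $P_i(u)\delta(s)e_i$. The determinant of these $m$ sections would have lowest Taylor term $P_1\cdots P_m\ne0$, contrary to the assumption. So there is an index $i$ for which no such element exists. By \eqref{reduce}, no element of $\n$ of any order has its leading term in $e_i\otimes\p$.

Let $Z$ be the span of the leading terms of the elements of $\n\cap\U_{\ge\rho}$. It is the associated graded space of $\n\cap\U_{\ge\rho}$, so it has the same dimension. Each of its nonzero bihomogeneous elements is a leading term, so $Z\cap(e_i\otimes\p)=0$. Also, $Z$ lies in the sum of the generalized eigenspaces of $L_0$ with $|\la|\ge\rho$. Hence $Z\subset V\otimes\p'$, where $\p'$ is the sum of the generalized eigenspaces of $L_*$ with eigenvalues of modulus at least $\rho/K$. Since $\dim\p'=Q(\rho/K)$, the bound follows.
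\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{top} and Corollaries \ref{Q1} and \ref{sums}}

We start with a version of Schur's lemma.

\begin{lemma}\label{schur}
Let $A$ and $B$ be smooth cocycles of the same dimension, with $A$ irreducible. A smooth intertwiner $C$ from $B$ to $A$ is either zero or invertible at every point.
\end{lemma}

\begin{proof}
Let $C\not\equiv0$. The set $U$ where $C$ has maximal rank is open and invariant, and the image of $C$ is smooth and $A$-invariant over $U$. By irreducibility, $C$ is invertible on $U$. So the product of $|\det A/\det B|$ over each periodic orbit in $U$ equals one. Liv\v{s}ic's theorem requires only the periodic orbits in a nonempty open invariant set \cite[Section 5]{Liv}; see also \cite[Section 3]{S13}. Hence $|\det A/\det B|=(\psi\circ f)/\psi$ for a positive H\"older function $\psi$. The continuous function $|\det C|/\psi$ is invariant, so it is a nonzero constant.
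\end{proof}

The next proposition says that an irreducible cocycle is determined by the matrix coefficients of a single pair of sections.

\begin{proposition}\label{coefficients}
Let $A$ be smooth and irreducible of dimension $d$, and let $B$ be smooth of dimension $d'\le d$. Let $\sigma_A,\sigma_B$ be $u$-sections on a common disc, and let $\tau_A,\tau_B$ be $s$-sections on a common disc, with $\sigma_A\not\equiv0$ and $\tau_A\not\equiv0$. If \eqref{equal} holds, then $d'=d$ and there is a smooth conjugacy $C$ from $B$ to $A$ such that $\sigma_A=C\sigma_B$ and $\tau_B=\tau_AC$.
\end{proposition}

\begin{proof}
We apply Section \ref{sec currents} to $F=A\oplus B$ and $\sigma=(\sigma_A,\sigma_B)$, at any periodic point $p$. By \eqref{equal}, $\tau=(\tau_A,-\tau_B)$ belongs to $\n^s$. We have $\U_\la=\U^A_\la\oplus\U^B_\la$ and $\s_\la=\s^A_\la\oplus\s^B_\la$.

\vskip.1cm
{\bf Step 1.} {\it Neither $\n^u$ nor $\n^s$ contains a nonzero current whose $B$-component is zero.}

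Suppose that $(\xi,0)\in\n^u$ is nonzero. By \eqref{reduce}, and by taking its real or imaginary part, we may assume that $\xi$ is a real $u$-section. It is orthogonal to all iterates of $\tau$. So all matrix coefficients of $\xi$ and $\tau_A$ vanish, contrary to irreducibility. For $\n^s$ we argue in the same way with $\sigma_A$.

\vskip.1cm
{\bf Step 2.} {\it We have $d'=d$, and $\n^s$ contains no nonzero current whose $A$-component is zero.}

By Proposition \ref{duality}, the annihilator in $\s^A_\la$ of the projection of $\n^u_\la$ to $\U^A_\la$ is $\{\eta:(\eta,0)\in\n^s_\la\}$. This is zero by Step 1, so the projection is onto. Also by Step 1, $\n^u_\la$ projects injectively to $\U^B_\la$. Let $\n$ be the space of $B$-components of the elements of $\n^u$ along $D$. By \eqref{count},
$$
\dim(\n\cap\U^B_{\ge\rho})\ge\dim\U^A_{\ge\rho}\ge d\,Q(K\rho).
$$
Suppose that $d'<d$, or that the order zero elements of $\n$ span $\CC^{d'}$ at no point. Then \eqref{count} or Lemma \ref{rank} gives
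$$
d\,Q(K\rho)\le(d-1)\,Q(\rho/K)\quad\text{for all }\rho>0.
$$
This is impossible, since $Q$ is positive for $\rho\le1$ and grows only polynomially in $\log(1/\rho)$. So $d'=d$, and the order zero elements of $\n$ span $\CC^d$ on a nonempty open set $O\subset D$.

Now let $(0,\eta)\in\n^s$ have order zero. Then $\eta$ is orthogonal to all iterates of the elements of $\n$. So it vanishes at the points of its domain that lie in $\bigcup_nf^nO$. These points are dense, so $\eta=0$. By \eqref{reduce}, the same holds for currents of any order.

\vskip.1cm
{\bf Step 3.} {\it Construction of intertwiners along the leaves of $p$.}

By Step 2 and Proposition \ref{duality}, $\n^u_\la$ projects onto $\U^B_\la$. By Lemma \ref{spectral}(ii), there are elements $(\xi^A_i,\xi^B_i)\in\n^u$, $i=1,\dots,d$, such that the $\xi^B_i$ have order zero and form a frame along $W^u(p)$ near $p$. Multiplying by a coordinate $s_j$, we get $(s_j\xi^A_i,0)\in\n^u$. By Step 1, $s_j\xi^A_i=0$ for all $j$, so $\xi^A_i$ has order zero as well.

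We define a smooth matrix function $C^u$ near $p$ in $W^u(p)$ by $\xi^A_i=C^u\xi^B_i$. Since $\n^u$ is closed under multiplication by functions,
\begin{equation}\label{Cu}
(C^u\xi,\xi)\in\n^u\quad\text{for every $\xi$ of order zero.}
\end{equation}
By Step 1, this property determines $C^u$ on any open subset of an unstable leaf. In particular, $C^u$ is real. If $C^u$ satisfies \eqref{Cu}, then so does $(AC^uB^{-1})\circ f^{-1}$ on the image of its domain. Hence $C^u$ extends to a smooth solution of \eqref{conj} and \eqref{Cu} along the unstable leaves of all points in the orbit of $p$.

Similarly, by Step 1 and Proposition \ref{duality}, $\n^s_\la$ projects onto $\s^A_\la$. We repeat the argument, with Step 2 in place of Step 1. This gives a smooth solution $C^s$ of \eqref{conj} along the stable leaves of the orbit of $p$ such that
\begin{equation}\label{Cs}
(\eta,-\eta C^s)\in\n^s\quad\text{for every $\eta$ of order zero.}
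\end{equation}

{\bf Step 4.} {\it Extension to $\M$.}

The currents in \eqref{Cu} and \eqref{Cs} are orthogonal. So $C^u=C^s$ wherever both are defined. We apply Lemma \ref{extend} to $f^q$ and the cocycle $C\mapsto A^q_x\,C\,(B^q_x)^{-1}$. It gives a smooth function $C$ on $\M$ that equals $C^u$ on $W^u(p)$ and $C^s$ on $W^s(p)$. Since $W^s(p)$ meets $W^u(fp)$ densely, $C=C^u$ on $W^u(fp)$ too. So \eqref{conj} holds on $W^u(p)$, and by continuity it holds everywhere.

Finally, $\sigma$ is orthogonal to the currents \eqref{Cs}. Thus $\sigma_A=C\sigma_B$ on a dense subset of its disc, and hence on the whole disc. In the same way \eqref{Cu} gives $\tau_B=\tau_AC$. In particular $C\not\equiv0$, and $C$ is a conjugacy by Lemma \ref{schur}.
\end{proof}

\subsection{Proof of Theorems \ref{top} and \ref{main}}
By ergodicity, $C(x)\ne0$ almost everywhere. Fix $y$ such that Proposition \ref{match} holds for almost every $x$, and fix a nonzero $w\in E^*_A(y)$. For such an $x$, take $v\in E_B(x)$ with $C(x)v\ne0$. By Propositions \ref{match} and \ref{coefficients}, $d'=d$ and there is a smooth conjugacy $\bar C$ with
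$$
\bar C(x)v=C(x)v\qquad\text{and}\qquad w\bar C(y)=wC(y).
$$
The difference of two smooth conjugacies satisfying the second equation is not invertible at $y$, so it is zero by Lemma \ref{schur}. Thus $\bar C$ does not depend on $x$ or $v$. The vectors $v$ with $C(x)v\ne0$ span $E_B(x)$, so $\bar C=C$ on $E_B(x)$ for almost every $x$. Uniqueness also follows from Lemma \ref{schur}. This proves Theorem \ref{top}.

A measurable conjugacy preserves the Lyapunov exponents of vectors, so it maps $E_B$ onto $E_A$. Hence Theorem \ref{main} follows. \qed

\subsection{Proof of Corollary \ref{Q1}}
If $A$ has one exponent, then $E_B(x)=\R^d$, and Theorem \ref{main} shows that the conjugacy is smooth. Otherwise, consider the self-conjugacy of $A$ that equals $\Id$ on $E_A$ and $2\,\Id$ on the other Oseledets spaces. By the uniqueness in Theorem \ref{main}, it is not smooth. \qed

\subsection{Proof of Corollary \ref{sums}}
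Let $C$ be a measurable conjugacy from $\bigoplus B_j$ to $\bigoplus A_i$, and let $B_j$ have the largest top exponent. Writing $C^{-1}C=\Id$ in components, we find $i$ and nonzero intertwiners $E_{B_j}\to E_{A_i}$ and $E_{A_i}\to E_{B_j}$. Theorem \ref{top} applies to at least one of them, so $A_i$ and $B_j$ are smoothly cohomologous.

By ergodicity, the measurable intertwiners between two cocycles form a finite-dimensional space. Idempotent intertwiners split a cocycle into a measurable direct sum. So the Krull--Schmidt theorem holds for measurable cocycles, and we can cancel $A_i$ and $B_j$. The result follows by induction. \qed

\section{Proofs of Theorems \ref{generic} and \ref{holder}}\label{sec generic}

\subsection{Proof of Theorem \ref{generic}}
Let $p$ be a point of period $q$, and let $\a_1,\dots,\a_d$ be the eigenvalues of $T=A^q_p$. We use the notation of Section \ref{sec currents} with $F=A$. Lemma \ref{spectral}, applied to the trivial scalar cocycle, gives a nowhere vanishing scalar current of order zero along $W^u(p)$ with eigenvalue $J$. Dividing by it, we regard order zero elements of $\U_{J\a}$ as sections. We do the same along $W^s(p)$.

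If $A$ is not irreducible, we take nonzero $\sigma$ and $\tau$ whose matrix coefficients all vanish, and we form the families \eqref{N}. Then $\sigma\in\n^u$ and $\tau\in\n^s$. Each leaf meets the domain of $\sigma$ or $\tau$ of the other type in a dense set. Therefore
\begin{equation}\label{noframe}
\text{$\n^u$ contains no frame along $W^u(p)$, and $\n^s$ contains none along $W^s(p)$.}
\end{equation}

{\bf (i)} We say that $A$ is {\em nonresonant} at $p$ if the $\a_i$ are distinct and no ratio $\a_i/\a_j$ is a nonempty product of eigenvalues of $\Lambda_u^{-1}$ and $\Lambda_s$. Locally this is a finite number of conditions, so it defines an open dense set of cocycles.

For a nonresonant cocycle, Lemma \ref{spectral} shows that $\U_{J\a_i}$ and $\s_{J\a_i}$ are one-dimensional. They are spanned by smooth complex sections $\sigma_i$ along $W^u(p)$ and $\tau_i$ along $W^s(p)$ such that
$$
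A^q_x\sigma_i(x)=\a_i\sigma_i(f^qx)\qquad\text{and}\qquad\tau_i(f^qx)A^q_x=\a_i\tau_i(x).
$$
The $\sigma_i$ form a frame near $p$, and hence along the whole leaf. So do the $\tau_i$. We say that $A$ is {\em twisting} if there is a homoclinic point $z\ne p$ with
$$
\tau_j(z)\sigma_i(z)\ne0\quad\text{for all }i,j.
$$

We claim that a nonresonant twisting cocycle is irreducible. Suppose not. By Proposition \ref{duality}, for each $i$ either $\sigma_i\in\n^u$ or $\tau_i\in\n^s$. By twisting, there are no $i,j$ with both $\sigma_i\in\n^u$ and $\tau_j\in\n^s$. So either all $\sigma_i$ lie in $\n^u$ or all $\tau_i$ lie in $\n^s$. This contradicts \eqref{noframe}.

For large $r$, the section $\sigma_i|D$ is an eigenvector for a simple isolated eigenvalue of the operator $\sigma\mapsto(A^q\sigma)\circ f^{-q}$ on $C^r(D)$. This operator depends continuously on $A$. Hence $\sigma_i(z)$ can be chosen to depend continuously on $A$, and so can $\tau_j(z)$. Thus twisting is an open condition.

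To prove density, fix a homoclinic point $z\ne p$. It is isolated in the closure of its orbit. We perturb $A$ in a small neighborhood of $z$ so that $A(z)$ becomes $A(z)g$, where $g$ is close to $\Id$. This does not change $\sigma_i(z)$, and it replaces $\tau_j(z)$ by $\tau_j(z)g$. For a dense set of real matrices $g$, all the numbers $\tau_j(z)g\sigma_i(z)$ are nonzero.

\vskip.1cm
{\bf (ii)} Bunching gives $\theta^q|\a_i|<|\a_j|$ for all $i,j$. By Lemma \ref{spectral}, the sum of the spaces $\U_{J\a_i}$ has dimension $d$. It consists of sections $\sigma_v$, $v\in\CC^d$, with $\sigma_v(p)=v$ and $A^q\sigma_v=\sigma_{Tv}\circ f^q$. Hence
$$
\sigma_v(z)=A^{nq}_{f^{-nq}z}\big(T^{-n}v+O(\theta^{nq}\|T^{-n}\|)\big),
$$
and letting $n\to\infty$ gives $\sigma_v(z)=H^u_{p,z}v$. Similarly, the sum of the spaces $\s_{J\a_i}$ consists of the sections $\tau_w(z)=wH^s_{z,p}$.

Suppose that $A$ is not irreducible, and let $Y=\{v\in\R^d:\sigma_v\in\n^u\}$. By Proposition \ref{duality} and invariance under complex conjugation, $\tau_w\in\n^s$ for all $w$ annihilating $Y$. By \eqref{noframe}, $Y$ is nonzero and proper. Orthogonality gives $H^u_{p,z}Y=H^s_{p,z}Y$ at all homoclinic points. So $Y$ extends to a continuous sub-bundle by Lemma \ref{parry}.

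Every real section in $\n^u$ takes values in this sub-bundle, since it is orthogonal to the sections $\tau_w$ on a dense subset of its domain. Along $W^u(p)$ such sections span the sub-bundle. Since $\n^u$ is invariant, the sub-bundle is $A$-invariant, a contradiction. \qed

\subsection{Proof of Theorem \ref{holder}}
Let $F=A\oplus B$. Its extreme exponents $\chi_\pm$ for $\mu$ are those of $A$, so $2(\chi_+-\chi_-)<\b\log(1/\theta)$ by \eqref{2bunch}. The exponents of an ergodic measure can be approximated by those of periodic orbits \cite[Theorem 1.4]{K}. So there is a point $p$ of period $q$ such that the largest and smallest moduli $\rho_\pm$ of the eigenvalues of $T=F^q_p$ satisfy
\begin{equation}\label{gap}
\rho_+^2\,\theta^{\b q}<\rho_-^2.
\end{equation}

Proposition \ref{match} gives sections $\sigma=(\sigma_A,\sigma_B)$ and $\tau=(\tau_A,-\tau_B)$, along an unstable and a stable leaf, with $\sigma_A\ne0$ and $\tau_A\ne0$. All their matrix coefficients for $F$ vanish. They are invariant under holonomies, because they are defined by the same limits. Let $\G$ be the set of all iterates of $\sigma$. Let $Y$ be the span of the vectors $H^s_{z,p}\sigma'(z)$, where $\sigma'\in\G$ and $z\in W^s(p)$ lies in the domain of $\sigma'$.

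Let $\eta$ be a holonomy invariant covector field along a stable leaf that annihilates the elements of $\G$ at all common points. Let $y\in W^u(p)$ lie on this leaf. We claim that the covector $w=\eta(y)H^u_{p,y}$ annihilates $Y$.

Take $v=H^s_{z,p}\sigma'(z)$. The points $z_n=f^{nq}z$, $y_n=f^{-nq}y$ and $x_n=[z_n,y_n]$ are $O(\theta^{nq})$-close to $p$. We push $\sigma'$ forward and pull $\eta$ back by $nq$ iterates, and we evaluate both at $x_n$. This gives
$$
0=wT^n\,\big(H^u_{y_n,p}H^s_{x_n,y_n}H^u_{z_n,x_n}H^s_{p,z_n}\big)\,T^nv=wT^{2n}v+O(\theta^{\b nq}\|T^n\|^2).
$$
The sequence $wT^{2n}v$ is an exponential polynomial whose bases have modulus at least $\rho_-^2$. By \eqref{gap} it vanishes identically. So $wv=0$, which proves the claim.

We first apply the claim to $\eta(z)=w'H^s_{z,p}$, where $w'$ annihilates $Y$. It shows that $H^u_{p,y}Y=H^s_{p,y}Y$ for all homoclinic $y$. By Lemma \ref{parry}, $Y$ extends to a $\b$-H\"older holonomy invariant family $Y(x)\subset\R^d\oplus\R^d$. This is the smallest holonomy invariant family that contains the elements of $\G$, so it is $F$-invariant. Applying the claim to $\eta=\tau$, we see that $\tau$ annihilates it.

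Consider the projection of $Y(x)$ to the first summand and its intersection with that summand. Both are invariant under $A$ and its holonomies. So they have constant dimension and are $\b$-H\"older. The projection is nonzero because $\sigma_A\ne0$, so it is all of $\R^d$. The intersection is proper because $\tau_A\ne0$, so it is zero. Thus $Y(x)$ projects injectively to the second summand and onto the first. It is therefore the graph of an isomorphism $C(x)$, which is the required conjugacy. \qed

\subsection{Proof of Corollary \ref{random}}
The cocycles are $\b$-H\"older for every $\b$, so \eqref{2bunch} holds for large $\b$. Their holonomies equal $\Id$ between points with the same coordinates $x_i$, $i\ge0$, and between points with the same coordinates $x_i$, $i<0$. So holonomy invariant sub-bundles and conjugacies are constant, and Theorem \ref{holder} applies. \qed

\section{Construction of Example \ref{ex}}

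Take linear coordinates near $0$ in which $f(u,s)=(\kappa u,\kappa^{-1}s)$. Let $v:\T^2\to\R^2$ be a smooth function that has nonnegative components, vanishes only at $0$, and equals $(u^4,s^2)$ near $0$. The matrix $A_0=\diag(\kappa^3,\kappa^{-3})$ satisfies $A_0v(x)=\kappa^{-1}v(fx)$ near $0$.

For $x\ne0$, let $P(x)\in SL(2,\R)$ be a smooth matrix function with first column $v(x)$. We define
$$
A(x)=P(fx)\left[\begin{array}{cc}\kappa^{-1}&t(x)\\0&\kappa\end{array}\right]P(x)^{-1}.
$$
On a punctured neighborhood of $0$, the constant matrix $A_0$ has this form for some smooth function $t$. Multiplying this function by a cutoff, we obtain a smooth cocycle $A$ on $\T^2$ that equals $A_0$ near $0$. Property (iii) is clear from the formula.

Since $A^n_xv(x)=\kappa^{-n}v(f^nx)$, recurrence shows that $v(x)$ has exponent $-\log\kappa$ almost everywhere. So the other exponent is $\log\kappa$. Choose $w(x)\in E_A(x)$ with $\det(v(x),w(x))=1$. Then $A(x)w(x)=\kappa\,w(fx)$, and the matrix with columns $v$ and $w$ is the measurable conjugacy required in (ii).

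Finally, let $\ell$ be a continuous invariant line field. Then $\ell(0)$ is a coordinate axis. Suppose that it is the first axis. Backward iterates of any other line under $A_0$ tend to the second axis, so $\ell$ equals the first axis on $W^u_{loc}(0)$. Hence $\ell=\R v$ on $W^u(0)\setminus\{0\}$, and by density on $\T^2\setminus\{0\}$. If $\ell(0)$ is the second axis, we reach the same conclusion using $W^s(0)$. But $\R v$ has no limit at $0$. This proves (i). \qed

\begin{thebibliography}{KSW}

\bibitem[AV]{AV} A. Avila and M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. Invent. Math. 181 (2010).

\bibitem[BV]{BV} C. Bonatti and M. Viana. Lyapunov exponents with multiplicity 1 for deterministic products of matrices. Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[Bu]{Bu} C. Butler. Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems. Israel J. Math. 227 (2018).

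\bibitem[CL]{CL} M. Ceki\'c and T. Lefeuvre. The holonomy inverse problem. J. Eur. Math. Soc. 27 (2025).

\bibitem[D]{D} J. DeWitt. Cocycles measurably conjugate to unipotent over hyperbolic systems. arXiv:2302.02911.

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz. Smooth rigidity for very non-algebraic expanding maps. J. Eur. Math. Soc. 25 (2023).

\bibitem[GL]{GL} S. Gou\"ezel and C. Liverani. Banach spaces adapted to Anosov systems. Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[H]{H} L. H\"ormander. The analysis of linear partial differential operators I. Springer, 1983.

\bibitem[J]{J} J.-L. Journ\'e. A regularity lemma for functions of several variables. Rev. Mat. Iberoamericana 4 (1988).

\bibitem[K]{K} B. Kalinin. Liv\v{s}ic theorem for matrix cocycles. Ann. of Math. 173 (2011).

\bibitem[KS13]{KS13} B. Kalinin and V. Sadovskaya. Cocycles with one exponent over partially hyperbolic systems. Geom. Dedicata 167 (2013).

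\bibitem[KS26]{KS26} B. Kalinin and V. Sadovskaya. Periodic data rigidity for cocycles and hyperbolic automorphisms. arXiv:2604.13401.

\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya and Z. J. Wang. Smooth local rigidity for hyperbolic toral automorphisms. arXiv:2111.01309.

\bibitem[Le]{Le} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In: Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[Liv]{Liv} A. N. Liv\v{s}ic. Cohomology of dynamical systems. Math. USSR Izvestija 6 (1972).

\bibitem[NT]{NT} V. Ni\c{t}ic\u{a} and A. T\"or\"ok. Regularity of the transfer map for cohomologous cocycles. Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[P]{P} W. Parry. The Liv\v{s}ic periodic point theorem for non-abelian cocycles. Ergodic Theory Dynam. Systems 19 (1999).

\bibitem[PP]{PP} W. Parry and M. Pollicott. The Liv\v{s}ic cocycle equation for compact Lie group extensions of hyperbolic systems. J. London Math. Soc. 56 (1997).

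\bibitem[PW]{PW} M. Pollicott and C. P. Walkden. Liv\v{s}ic theorems for connected Lie groups. Trans. Amer. Math. Soc. 353 (2001).

\bibitem[R]{R} D. Ruelle. Ergodic theory of differentiable dynamical systems. Publ. Math. IH\'ES 50 (1979).

\bibitem[S13]{S13} V. Sadovskaya. Cohomology of $GL(2,\R)$-valued cocycles over hyperbolic systems. Discrete Contin. Dyn. Syst. 33 (2013); arXiv:1008.2564.

\bibitem[S15]{S15} V. Sadovskaya. Cohomology of fiber bunched cocycles over hyperbolic systems. Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[Sch]{Sch} K. Schmidt. Remarks on Liv\v{s}ic' theory for nonabelian cocycles. Ergodic Theory Dynam. Systems 19 (1999).

\end{thebibliography}

\end{document}
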